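\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\calF}{\mathcal{F}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\bdy}{\partial}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{step}{Step}

\title[Fibrations and translation length in the Pachner graph]{Fibrations of 3-manifolds and translation length in the Pachner graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a compact orientable 3-manifold that can be triangulated with $t$ tetrahedra. We show that every fibration of $M$ over the circle with fiber of negative Euler characteristic has a layered triangulation with at most $Ct$ tetrahedra, where $C$ is a universal constant. So the number of Pachner moves needed to layer the monodromy is, up to a universal factor, the same for all fibrations of $M$, and it is the triangulation complexity of $M$. It follows that asymptotic translation length in the Pachner graph is bounded above and below over all fibrations of a hyperbolic 3-manifold, and is comparable to the volume when there are no short geodesics. We also prove two conjectures of Lackenby and Purcell, extending their theorem for a fixed closed fiber to fibers with boundary and to reducible monodromies.
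\end{abstract}

\maketitle

\section{Introduction}

A fibered 3-manifold with first Betti number at least two fibers over the circle in infinitely many ways. The fibrations are the integral points of the open cones over the fibered faces of the Thurston norm ball \cite{Thu86}, and when the manifold is hyperbolic their fibers have unbounded complexity. Each numerical invariant of mapping classes thus gives a function on the set of fibrations, and one would like to know what its values say about the manifold.

Three theorems answer this for pseudo-Anosov maps of a fixed surface $S$. Translation length in the pants graph is comparable to the volume of the mapping torus, by Brock \cite{Bro03}. Asymptotic translation length in the arc complex is comparable to the area of the maximal cusp, by Futer and Schleimer \cite{FS14}. For closed $S$, translation length in the mapping class group is comparable to the least number of tetrahedra in a triangulation, by Lackenby and Purcell \cite{LP24}.

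In all three theorems the constants depend on $S$, so the comparison deteriorates as the fibration varies. Our starting point is the work of Strenner \cite{Str18}, which measures this deterioration for the arc complex. Inside a $d$-dimensional slice of a fully-punctured fibered face, the asymptotic translation length decays like $|\chi(S)|^{-1-1/d}$ or faster, and for $d\ge2$ the normalized function is nowhere continuous, although the cusps never change. Here we exhibit a graph in which translation length measures an invariant of the manifold with \emph{universal} constants.

Throughout, $M$ is a compact orientable 3-manifold, possibly with boundary, that fibers over the circle with connected fiber $S$ and monodromy $f$. We assume that $\chi(S)<0$, but not that $f$ is pseudo-Anosov. The \emph{triangulation complexity} $\Delta(M)$ is the least number of tetrahedra from which $M$ can be built by gluing faces in pairs.

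A \emph{Pachner move} changes one simplicial triangulation of $S$ into another by flipping an edge, by dividing a triangle into three, by dividing a triangle into two at a new vertex on $\bdy S$, or by undoing one of these divisions. The \emph{Pachner graph} $\calP(S)$ has a vertex for each isotopy class of simplicial triangulations, with any number of vertices, and an edge for each move. The \emph{asymptotic translation length} of $f$ in this graph is
\[
\ell_\calP(f)=\lim_{n\to\infty}\frac{d_\calP(T,f^n(T))}{n},
\]
where $T$ is any triangulation.

Let $T_0,\dots,T_N$ be triangulations related by successive Pachner moves, with $T_N=f(T_0)$ for some representative of the monodromy. Extend the sequence in both directions by $T_{i+N}=f(T_i)$. We call it \emph{complete} if no simplex survives forever. Each move amounts to laying a tetrahedron on $S$, and a complete sequence produces a \emph{layered triangulation} of $M$ with $N$ tetrahedra (Lemma~\ref{lem:layer}). The \emph{layering length} $L(f)$ is the least $N$ for which there is a complete sequence.

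\begin{theorem}\label{thm:main}
There is a universal constant $C$ such that
\[
\Delta(M)\le L(f)\le C\,\Delta(M)
\]
for every $M$ as above and every fibration of $M$ with connected fiber of negative Euler characteristic.
\end{theorem}

The constant does not depend on the manifold, on the fibered face, or on the genus and the number of boundary components of the fiber. In particular, the layering lengths of any two fibrations of one manifold differ by a factor of at most $C$.

For asymptotic translation lengths we obtain the following. Here $M_n$ is the mapping torus of $f^n$ and $v_3$ is the volume of the regular ideal tetrahedron.

\begin{corollary}\label{cor:stable}
With the same constant $C$,
\[
\limsup_{n\to\infty}\frac{\Delta(M_n)}{n}\le\ell_\calP(f)\le C\inf_{n\ge1}\frac{\Delta(M_n)}{n}.
\]
If the interior of $M$ is hyperbolic, then every fibration of $M$ satisfies
\[
\vol(M)/v_3\le \ell_\calP(f)\le C\,\Delta(M).
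\]
If moreover $M$ has no closed geodesic shorter than $\eps$, then $\ell_\calP(f)\le C(\eps)\vol(M)$, where $C(\eps)$ depends only on $\eps$.
\end{corollary}

Unlike Fried's entropy function \cite{Fri82} and Strenner's functions, $\ell_\calP$ therefore needs no normalization, and it stays bounded near the boundary of a fibered face. There is also a version for products.

\begin{theorem}\label{thm:product}
There is a universal constant $C'$ with the following property. If $S$ is closed and a triangulation of $S\times[0,1]$ with $t$ tetrahedra restricts to simplicial triangulations $T_0$ and $T_1$ of the two ends, then $d_\calP(T_0,T_1)\le C't$.
\end{theorem}

\subsection*{A fixed fiber}

Lackenby and Purcell conjectured that their theorem extends to fibers with boundary, and that it extends to monodromies that are not pseudo-Anosov \cite[Section 1.4]{LP24}. We prove both conjectures. Let $\Mod(S)$ be the mapping class group, where isotopies need not fix $\bdy S$ pointwise, and let $|\cdot|$ be a word length on it.

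\begin{theorem}\label{thm:fixed}
Let $S$ be a compact connected orientable surface with $\chi(S)<0$. For $f\in\Mod(S)$ of infinite order with mapping torus $M$, the quantities
\[
\Delta(M),\qquad \min_{g\in\Mod(S)}|g^{-1}fg|,\qquad \lim_{n\to\infty}\frac{|f^n|}{n}
\]
agree up to factors that depend only on $S$ and the generating set.
\end{theorem}

The finitely many conjugacy classes of finite order have to be excluded, since the third quantity vanishes for them.

Lackenby and Purcell work with flips between one-vertex triangulations. The next result shows that universal constants are impossible in that graph, so the freedom to add vertices in Theorem~\ref{thm:main} is essential.

\begin{theorem}\label{thm:example}
Let $M$ be a closed hyperbolic 3-manifold with a fibered face of positive dimension. The least number of flips taking some one-vertex triangulation of the fiber to its image under the monodromy is unbounded over the fibrations in this face.
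\end{theorem}

We leave two questions open.

\begin{question}
Suppose that $\bdy S\neq\emptyset$ and $f$ is pseudo-Anosov. Does Theorem~\ref{thm:main} hold for flips between ideal triangulations, that is, in the dual graph of the arc complex?
\end{question}

\begin{question}
Does $\ell_\calP$ extend to a continuous function on each fibered face?
\end{question}

\subsection*{Related results}

The closest earlier work is \cite{LP24}, and we follow its general plan. One cuts $M$ along normal and almost normal fibers and pushes each almost normal fiber to its neighbors, crossing a whole $I$-bundle of parallel discs in one step. The existence of almost normal surfaces and the one-sided normalization go back to Rubinstein, Thompson, Stocking and Schleimer \cite{Rub95,Tho94,Sto00,Sch01}. In Section~\ref{sec:sweep} we prove the versions we need, allowing boundary, in Dunwoody's language of patterns \cite{Dun85}.

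Lackenby and Purcell carry a spine of $S$ through this process, at a cost that depends on the genus, and bundles over annuli are their hardest case. The new ingredient here is Section~\ref{sec:tri}. We triangulate all the fibers at once, so that parallel parts of consecutive fibers are triangulated identically, much as they are identified in a branched surface \cite{FO84}. Only a linear number of triangles is then ever changed. We also choose the auxiliary edges to be shortest geodesics, and this bounds the twisting in the annuli. The results above are deduced in Sections~\ref{sec:proof} and~\ref{sec:example}.

Some estimates that are independent of the fiber were known before. Agol's veering triangulation \cite{Ago11} is layered for all fibrations in a fully-punctured face, and Minsky and Taylor \cite{MT17} use its size to bound subsurface projections. Liu \cite{Liu23} bounds the entropy of all monodromies of a closed hyperbolic manifold using Heegaard Floer homology. Bundles of parallel discs are also used by Jackson \cite{Jac23}, who estimates $\Delta$ for Seifert fibered spaces with boundary, and by Baroni \cite{Bar26}, who shows that fiberedness is in NP. For the comparison between flips of a polygon and tetrahedra, see \cite{Wan22}.

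\section{Background}

\subsection{Conventions}\label{sec:conv}

All constants implied by $O(\cdot)$ are universal, and $I=[0,1]$. Triangulations of surfaces are simplicial, except for those described as one-vertex.

A \emph{fiber} is a properly embedded surface in $M$ isotopic to $S$. Disjoint fibers cut $M$ into copies of $S\times I$, which are irreducible and aspherical, and an embedded surface homotopic rel boundary to a fiber is a fiber \cite{Wal68}. After cutting along a surface we distinguish its two copies. If $H$ and $H'$ are fibers in such a product $R$, then there is a homeomorphism $H\to H'$ homotopic in $R$ to the inclusion, and it is unique up to isotopy. We use it to compare triangulations of $H$ and $H'$.

\subsection{Pachner moves in discs and annuli}

The \emph{support} of a move is the union of the open simplices that it removes. It is an open subset of $S$.

\begin{lemma}\label{lem:moves}
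Let $T$ and $T'$ be triangulations of $S$ and let $U$ be a compact subsurface that is a subcomplex of both. Suppose that they agree on the closure of $S-U$ and have $n$ triangles in $U$ altogether. Then $T$ can be turned into $T'$ by isotopies and Pachner moves supported in $U$, where the number of moves is
\begin{enumerate}[(i)]
\item $O(n)$, if $U$ can be divided into embedded discs that are subcomplexes of both triangulations;
\item $O(n+k)$, if $U$ is an annulus spanned by embedded edge paths $\gamma$ of $T$ and $\gamma'$ of $T'$, and a lift of $\gamma$ to the universal cover of $U$ meets at most $k$ lifts of $\gamma'$.
\end{enumerate}
\end{lemma}

\begin{proof}
An edge can be subdivided with at most two moves. So in (i) we may assume that $T$ and $T'$ agree on the boundaries of the discs. Order the triangles of one disc so that every initial union is a disc. Divide the first triangle into three, with new vertex $v$. Each later triangle meets the union of the earlier ones in one or two edges, and is absorbed into the star of $v$ by a flip or by undoing a division, respectively. With one move per triangle, the disc becomes the cone over its boundary. Coning all the discs takes $T$ and $T'$ to the same triangulation.

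For (ii), choose two vertices on each component of $\bdy U$. Join them in pairs by two disjoint spanning arcs that follow $\bdy U$, then $\gamma$, then $\bdy U$. These arcs cross $O(n)$ edges, so by (i) we may subdivide $T$ to contain them. Do the same for $T'$, with the same pairing. The two pairs of arcs differ by a power $\tau^j$ of the Dehn twist in $U$, with $|j|=O(k+1)$.

Let $T''$ be a triangulation with $O(n)$ triangles in $U$ that contains the first pair of arcs and restricts to one fixed triangulation on a smaller concentric annulus. By (i), we can pass from $T$ to $T''$ and from $\tau^j(T'')$ to $T'$ in $O(n)$ moves. A twist in the smaller annulus costs $O(1)$ moves, by applying (i) to a common subdivision.
\end{proof}

Coning the star of an interior vertex $v$ removes $v$ and returns the same triangulation up to isotopy. If $v\in\bdy S$, the same effect is achieved by coning the star, subdividing a boundary edge at $v$, removing $v$ and undoing the coning. We call this \emph{refreshing} $v$. It costs $O(\deg v)$ moves and removes every simplex containing $v$.

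\subsection{Layered triangulations}

\begin{lemma}\label{lem:layer}
We have $\Delta(M)\le L(f)$ and $\ell_\calP(f)=\lim L(f^n)/n=\inf L(f^n)/n$.
\end{lemma}

\begin{proof}
Let $(T_i)$ be complete with period $N$. The supports of the moves cover $S$. By compactness and periodicity, there is an $m$ such that any $m$ consecutive supports cover $S$. Choose continuous functions $b_i\ge0$ on $S$, positive exactly on the support of the move $T_i\to T_{i+1}$, with $b_{i+N}\circ f=b_i$. Put $h_0=0$ and $h_{i+1}=h_i+b_i$. Then $h_i\to\pm\infty$ uniformly as $i\to\pm\infty$. The closures of the sets $\{(x,s):h_i(x)<s<h_{i+1}(x)\}$ are tetrahedra that triangulate $S\times\RR$. The map $(x,s)\mapsto(f(x),s+h_N(f(x)))$ shifts their indices by $N$, and its quotient is $M$. Hence $\Delta(M)\le N$.

A path from $T$ to $f^n(T)$ becomes complete when we refresh all vertices of $T$. So $n\ell_\calP(f)\le L(f^n)\le d_\calP(T,f^n(T))+O(|T|)$, where $|T|$ is the number of triangles.
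\end{proof}

\subsection{Normal surfaces}

\begin{lemma}\label{lem:prep}
The manifold $M$ has a triangulation with $O(\Delta(M))$ tetrahedra in which each boundary torus has one vertex, no boundary edge is parallel to $\bdy S$, and no two faces of the same tetrahedron are glued together.
\end{lemma}

\begin{proof}
Take the second barycentric subdivision of a minimal triangulation. In a boundary torus $Y$ with $n$ triangles, choose a subgraph $\Theta$ without vertices of degree one whose complement is a disc. Attach a collar $Y\times I$, divided into cells by $\Theta\times I$, and erase the vertices of degree two from the outer copy of $\Theta$. The barycentric subdivision of this collar has $O(n)$ tetrahedra, and its outer boundary is one of two triangulated tori. So $O(1)$ further tetrahedra produce a one-vertex boundary. If one of its edges is parallel to $\bdy S$, flip it by adding a tetrahedron. Finally, divide every tetrahedron into four.
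\end{proof}

We fix such a triangulation and let $t$ be its number of tetrahedra. An arc in a face is \emph{returning} if its ends lie on the same side of the face, and \emph{normal} otherwise. Normal surfaces are \emph{parallel} if they are normally isotopic. We use the following standard facts; see \cite{Mat07}, \cite{Tho94} and \cite{JS03}, respectively.

\begin{enumerate}
\item[(N1)] There is a normal fiber. The number of disjoint, pairwise non-parallel, connected two-sided normal surfaces is bounded.
\item[(N2)] A simple closed curve made of normal arcs on the boundary of a tetrahedron has length $3$ or $4k$. Disjoint curves of length more than $3$ are parallel. A curve of length at least $8$ has, on each side, a subarc of an edge that meets it exactly in its two endpoints. For an \emph{octagon} there is one such subarc on each side, and their endpoints interleave. A curve of length at least $12$ meets some edge at least three times.
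\item[(N3)] Disjoint essential normal curves in a one-vertex torus are normally isotopic to parallel straight lines.
\end{enumerate}

By (N3), every boundary edge crosses every fiber with normal boundary, always in the same direction.

\section{Sweepouts via patterns}\label{sec:sweep}

\subsection{Patterns}

Let $R\cong S\times I$ be a region between two normal fibers, its \emph{ends}. A properly embedded surface $G\subset R$ that misses the ends and is transverse to the triangulation is \emph{admissible} if it consists of one fiber and some spheres, and its boundary is normal.

The \emph{pattern} $X$ of a surface is its intersection with the 2-skeleton, with the closed curves inside faces deleted. We consider it up to isotopies that preserve the simplices and the ends. Its \emph{weight} is the number of its points on edges. It meets the boundary of each tetrahedron in disjoint simple closed curves, and capping these with discs gives a surface $\Sigma(X)$. A pattern is \emph{good} if it is the pattern of an admissible surface.

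\begin{lemma}\label{lem:cap}
If $G$ is admissible with pattern $X$, then $\Sigma(X)$ is admissible. Position $\Sigma(X)$ so that it agrees with $G$ near $X$ and uses the capping discs that already lie in $G$. Then its fiber is obtained from the fiber of $G$ by replacing disjoint discs with some of the other capping discs.
\end{lemma}

\begin{proof}
We get $\Sigma(X)$ by compressing $G$ along the closed curves in the faces, compressing inside the tetrahedra, and discarding components inside tetrahedra. Each compression is along a curve that bounds a disc in the surface, so it only splits off a sphere. Hence $\Sigma(X)$ is admissible.

Remove the new discs from the fiber of $\Sigma(X)$. What remains is a connected subsurface of $G$ carrying $\pi_1(R)$, so it lies in the fiber of $G$. Its frontier curves are null-homotopic, so they bound complementary discs there.
\end{proof}

A \emph{segment} of $X$ is a subarc $s\subset R$ of an edge between two consecutive points of $X$. To \emph{cancel} $s$ is to delete these two points and, in every face along the edge, to join the two arcs that ended there. We discard closed curves and denote the resulting pattern by $X/s$.

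An \emph{edge disc} for $s$ is a disc in a tetrahedron, bounded by $s$ and an arc of $G$, and otherwise disjoint from $G$ and the 2-skeleton. Pushing $G$ across it changes the pattern to $X/s$. We call $s$ a \emph{chord} of a curve $c$ of $X$ if it appears on the boundary of the tetrahedron containing $c$ with both endpoints on $c$. A chord has an edge disc for $\Sigma(X)$, so cancelling it preserves goodness. By (N3), chords of good patterns lie on interior edges.

A good pattern without chords is normal. Indeed, suppose a curve meets an edge of its tetrahedron twice. Any other curve crosses the subarc between two consecutive such points an even number of times. So the ends of $R$, being normal, miss this subarc, and an innermost subarc of this kind is a chord.

\subsection{Finding octagons}

\begin{proposition}\label{prop:oct}
Suppose that $R$ contains no vertex and no normal sphere, that its ends are not parallel, and that every normal fiber in $R$ is parallel to an end. Then $R$ contains a fiber made of normal discs and exactly one octagon.
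\end{proposition}

\begin{proof}
Suppose not. There are exactly two normal good patterns, $X_0$ and $X_1$. Call a segment of a good pattern $X$ \emph{legal} if it is a chord or joins different components of $\Sigma(X)$. A \emph{saddle} is a band surgery between two arcs of a pattern in an interior face. We construct a function $\nu$ on good patterns such that $\nu(X_i)=i$, and $\nu$ is unchanged by cancelling a legal segment and by a saddle between good patterns.

This will be a contradiction. During a generic isotopy of admissible surfaces, the pattern changes by saddles and at tangencies with edges. We may arrange that each of the latter creates or removes a returning arc, and hence a chord. So $\nu$ is an isotopy invariant. But the annuli $R\cap\bdy M$ contain no vertices, so the two ends of $R$ are isotopic through surfaces with normal boundary.

We use induction on the weight. Assume that $\nu$ has been defined, with the required properties, for weights less than $w$. It is then invariant under isotopies through weights less than $w$. Let $X$ be good of weight $w$.

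\setcounter{step}{0}
\begin{step}[Two discs]
Suppose that distinct segments $s,s'$ have edge discs for one admissible surface $G$ with pattern $X$, and that the discs are disjoint except possibly for a common endpoint of $s$ and $s'$. We claim that $\nu(X/s)=\nu(X/s')$.

If the discs are disjoint, then after pushing across either we can push across the other, and both values equal $\nu((X/s)/s')$. Otherwise they lie in a ball in which $G$ is a disc crossing the edge three times, in the shape of the letter S. Both pushes straighten it, and the results are isotopic through surfaces of weight $w-2$.
\end{step}

\begin{step}[All chords give the same value]
By Step 1, two chords give the same value of $\nu(X/s)$ unless they are chords of the same curve with interleaved endpoints. In particular, chords on the same side of a curve give the same value. Suppose that both values occur. Then only one curve $c$ has chords, it has them on both sides, and each chord on one side interleaves with each chord on the other.

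An innermost returning arc would give a chord that interleaves with nothing. So all arcs are normal. By (N2), a family of parallel curves of length at least $8$ has a chord on each of its two outer sides. So $c$ is the only curve of length at least $8$. It cannot meet an edge three times, since that would give chords on opposite sides with a common endpoint. Thus $c$ is an octagon.

By assumption, the octagon does not lie on the fiber $H$ of $\Sigma(X)$, so $H$ is normal. Cancel either chord of $c$, and keep cancelling chords until the pattern is normal. This never affects $H$, and there are no normal spheres, so the result is the pattern of $H$. Hence both chords give the same value after all.

If $X$ is not normal, we may therefore define $\nu(X)=\nu(X/s)$ for any chord $s$. If $X=X_i$, then there are no legal segments and we put $\nu(X)=i$.
\end{step}

\begin{step}[Other legal segments]
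Let $s$ join different components of $\Sigma(X)$. One of them is a sphere, so $X$ is not normal and has a chord $s'$. Join the two components by a thin tube that runs beside $s$ inside a tetrahedron and avoids an edge disc for $s'$. The resulting surface is admissible, has pattern $X$, and has edge discs for $s$ and $s'$ as in Step 1. So $X/s$ is good and $\nu(X/s)=\nu(X/s')=\nu(X)$.
\end{step}

\begin{step}[Saddles]
Let distinct good patterns $X,X'$ of weight $w$ differ by a saddle in a face $\sigma$. A system of normal arcs is determined by its endpoints, so one of the patterns, say $X$, has a returning arc in $\sigma$. Take an innermost one, with chord $s$. If the saddle does not involve this arc, then $s$ is a chord of both patterns, and $X/s$ and $X'/s$ are equal or differ by a saddle. So $\nu(X)=\nu(X')$.

If the saddle involves this arc, then $X'/s=X/s$, and it suffices to show that $s$ is legal for $X'$. Let $a,b$ be the arcs of $X'$ in $\sigma$ at the ends of $s$. If they lie on one curve in either of the two tetrahedra adjacent to $\sigma$, then $s$ is a chord. Otherwise $\Sigma(X)$ is obtained from $\Sigma(X')$ by adding a tube from $a$ to $b$; here we use that the two tetrahedra are distinct. Both surfaces are admissible, so the tube adds no genus. Hence it joins different components, and so does $s$.\qedhere
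\end{step}
\end{proof}

\subsection{Slabs}

By (N1) there is a maximal family $\calF$ of disjoint, pairwise non-parallel normal surfaces, each a fiber, a sphere or the link of a boundary vertex, that contains a fiber and all vertex links. Let $R$ be the region between consecutive fibers of $\calF$, with lower end $F_0$ and upper end $F_1$. Every normal fiber in $R$ is parallel to an end. We associate to $R$ one or two \emph{slabs}, each lying between a \emph{source} and a \emph{target}.

\begin{enumerate}
\item[(A)] If $R$ contains a boundary vertex, let $Z$ be the link of one such vertex. The source is $F_0\cup Z$ and the target is $F_1$.
\item[(B)] Otherwise, suppose that $R$ contains spheres of $\calF$. Choose an outermost one, $Z$, that is joined to an end $F_i$ by a subarc of an edge with interior disjoint from $\calF$. The source is $F_i\cup Z$ and the target is $F_{1-i}$.
\item[(C)] In the remaining case Proposition~\ref{prop:oct} applies. The fiber with an octagon is the source of two slabs, with targets $F_0$ and $F_1$.
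\end{enumerate}

In cases (A) and (B), the slab is $R$ minus the ball cut off by $Z$. To see that $Z$ exists in (B), remove from $R$ the balls bounded by the outermost spheres. The rest is connected and contains no vertices. The 2-skeleton cuts it into blocks, and the normal discs on the boundary of one block are connected to each other by subarcs of edges. If no such subarc joined a sphere to a fiber, then no block could touch both, and blocks of the two kinds could not be adjacent. This contradicts connectedness.

Let $F$ be the union of all sources and targets. From now on we ignore the other members of $\calF$.

\subsection{Strata}

Thicken the triangulation to a handle decomposition of $M$, with one handle for each simplex. The surface $F$ meets the edge, face and tetrahedron handles in discs, called \emph{cells}. Three cells meet at each interior corner. The surface $F$ also cuts the handles into \emph{pieces}, and we only consider the pieces that lie in slabs.

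In case (A), three consecutive ends of boundary edges point downward from the chosen vertex, by (N3). So three edge pieces on $\bdy M$ join $Z$ to $F_0$. Together with the two boundary face pieces between them, they form a ball that we call the \emph{initial band}.

A piece is \emph{special} if it does not lie between two parallel cells. The three edge pieces of each initial band, and all pieces adjacent to these three, are also declared special. The other pieces are \emph{regular}. A cell is special if it lies on a special piece. The cells in one handle fall into at most five parallel families. Hence each handle contains $O(1)$ special pieces and special cells, and the special cells have $O(t)$ sides in total.

A \emph{stratum} is a component of the union of the regular pieces of a slab. It is an $I$-bundle over a compact surface, with horizontal boundary in $F$. It contains all edge pieces adjacent to any of its face or tetrahedron pieces. A \emph{through stratum} is one that joins the source to the target. By (N3), a regular edge piece on $\bdy M$ joins the source to the target. So every stratum that meets $\bdy M$ is a through stratum.

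\subsection{Cancelling a stratum}

We think of the source as pushed slightly into its slab, and shorten the pieces accordingly. To \emph{cancel} a stratum $N$ is to cancel the segments in all of its edge pieces. We write $X/N$ for the result.

\begin{lemma}\label{lem:step}
Let $G=\Sigma(X)$ be an admissible surface in a slab, with fiber $H$. Let $N$ be a stratum disjoint from $\bdy M$ that meets $G$ exactly in its horizontal boundary. Suppose that one of its segments is a chord of a curve in a special piece. Then $N=B\times I$ with $B$ planar, and there is an admissible surface $G'$ with pattern $X/N$ that differs from $G$ only in $N$ and the adjacent special pieces. The fiber of $G'$ is either $H$, or is obtained from $H$ in one of two ways.
\begin{enumerate}[(i)]
\item A disc is replaced by a disc in the adjacent special pieces.
\item An annulus $U$ is replaced by $b\times I$, where $b$ is a component of $\bdy B$.
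\end{enumerate}
In case (ii), $U$ contains $B\times\bdy I$ and a band $\rho$ joining $e\times0$ to $e\times1$, where $e$ is a short arc in another component $b_0$ of $\bdy B$. The band is homotopic in $R$, rel its ends, to $e\times I$. All components of $\bdy B\times\bdy I$ other than those over $b$ and $b_0$ are null-homotopic in $U$.
\end{lemma}

\begin{proof}
Thicken the part of the chord's edge disc that lies in the special piece to $D\times[-1,1]$. This meets $G$ in a band $\rho$ and meets $N$ in a vertical square $e\times I$. Let $Q$ be the union of $\rho$ and the horizontal boundary of $N$. It is connected, so it lies in one component $K$ of $G$. Define $G'$ by replacing $Q$ with the rest of the boundary of $N\cup(D\times[-1,1])$, pushed slightly into the adjacent special pieces. Its pattern is $X/N$.

Let $B$ be the base of $N$. For an arc $\delta\subset B$ with ends on $e$, the vertical square over $\delta$ and two copies of $D$ form a disc with boundary $\hat\delta\subset Q$. So $\hat\delta$ bounds a disc in $K$. If $B$ were not planar, we could choose $\delta$ to cross a simple closed curve exactly once. A component of the preimage of that curve in $Q$ would then have algebraic intersection number $\pm1$ or $\pm2$ with $\hat\delta$, which is impossible. So $B$ is planar, and $N=B\times I$ because $M$ is orientable.

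Let $b_0,\dots,b_k$ be the components of $\bdy B$, with $e\subset b_0$. Choose disjoint arcs $\delta_1,\dots,\delta_k$ with ends on $e$, where $\delta_j$ cuts off an annulus containing $b_j$. Then $c_j=\hat\delta_j$ cobounds a pair of pants in $Q$ with $b_j\times\bdy I$. Let $c_0$ be the remaining component of $\bdy Q$, which runs along $b_0\times\bdy I$ and $\rho$. Each of $c_0,\dots,c_k$ bounds a disc in $K$. So they cut $K$ into a planar subsurface of $Q$ and distinct surfaces $E_0,\dots,E_k$, where $E_j$ is cut off by $c_j$.

In passing to $G'$, the component $K$ is replaced by $k+1$ components. For $j\ge1$ the pair of pants in $E_j$ is exchanged for $b_j\times I$, and $E_0$ is capped by the disc formed from $(b_0-e)\times I$ and $D\times\{\pm1\}$. Each new component is homeomorphic to $E_j$ with a disc attached. If $K$ is a sphere, they are all spheres. If $K=H$, then exactly one $E_i$ is not a disc, and its complement is a disc. The case $i=0$ gives (i).

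For $i\ge1$, put $b=b_i$ and let $U$ be the union of the disc bounded by $c_i$ and the adjacent pair of pants. The curves $b_j\times\bdy I$ with $j\ne0,i$ lie in the discs $E_j\subset U$. It remains to see that the new surface is a fiber. Let $\alpha$ be an embedded path in $B$ from a point $q\in b$ to $e$, meeting $b$ only at $q$. The paths $\alpha\times0$ and $\alpha\times1$, joined across $\rho$, form a spanning arc $\hat\alpha$ of $U$ that is homotopic in $R$, rel endpoints, to $q\times I$. The annuli $U$ and $b\times I$ can be oriented to have the same oriented boundary, because $Q$ and $b\times I$ lie on the boundary of $N\cup(D\times[-1,1])$. Hence there is a homeomorphism
\begin{equation}\label{eq:annulus}
U\to b\times I,\qquad\text{fixing the boundary and taking $\hat\alpha$ to $q\times I$.}
\end{equation}
Since $R$ is aspherical, it is homotopic rel boundary to the inclusion. This gives (ii).
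\end{proof}

\subsection{Sweeping a slab}

Let $G_0$ be the source of a slab and let $H_0$ be its fiber. We define admissible surfaces $G_1,\dots,G_m$, with fibers $H_1,\dots,H_m$, and call this sequence the \emph{sweep} of the slab. In each step we first build an admissible surface $G_j'$ from $G_j$. Then we let $G_{j+1}$ be the surface $\Sigma(X)$ for the pattern $X$ of $G_j'$, as in Lemma~\ref{lem:cap}.

The first step depends on the case.

\begin{enumerate}
\item[(A)] Let $G_0'$ be the boundary connected sum of $H_0$ and $Z$ along the initial band. This pushes $\bdy H_0$ across the vertex and keeps it normal. It replaces a disc of $H_0$ meeting $\bdy H_0$ in an arc.
\item[(B)] The arc joining $Z$ to $H_0$ lies in a stratum $B\times I$ with $B\times0\subset H_0$ and $B\times1\subset Z$. Obtain $G_0'$ by exchanging $B\times\bdy I$ for $\bdy B\times I$. Since $Z$ is a sphere, $B$ is planar and this caps off each frontier curve of $H_0-(B\times0)$ with a disc. These curves are therefore inessential in $H_0$. So $G_0'$ is admissible, and its fiber is obtained from $H_0$ by replacing a disc.
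\item[(C)] Apply Lemma~\ref{lem:step} to the chord of the octagon that lies in the slab.
\end{enumerate}

Suppose that $j\ge1$ and $G_j$ is not normal. Then it has a chord $s$. We claim that $s$ lies in the slab. Otherwise it would cross a curve of the source twice, so we would be in case (C) and $s$ would contain the other chord of the octagon. But on the side of the slab, the endpoints of that chord are separated by the chord cancelled in the first step, which $G_j$ avoids. So the endpoints of $s$ could not lie on one curve.

Thus $s$ lies in an interior edge piece with both ends on the source. Its stratum $N$ is not a through stratum, so it misses $\bdy M$. By induction, $G_j$ misses the strata already cancelled and meets every other regular piece in its cells on the source. Hence Lemma~\ref{lem:step} applies to $N$ and gives $G_j'$. The weight drops at each step, so we reach a normal surface $G_m$.

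\begin{lemma}\label{lem:end}
The fiber $H_m$ is parallel to the target. Every stratum that meets the target is a through stratum, and the cells of $H_m$ in regular pieces are exactly the source sides of the through strata. The horizontal boundary of every other stratum is planar.
\end{lemma}

\begin{proof}
The fiber $H_m$ is parallel to an end of $R$. In cases (A) and (B), $Z$ is joined to $H_0$ by a cancelled segment, so it lies between $H_0$ and $H_m$. In case (C), the octagon lies between $H_m$ and the end that is not the target. A region between parallel fibers contains no vertex link, normal sphere or octagon. So $H_m$ is parallel to the target, and the region between them misses the source.

The parallelism pairs the points of $H_m$ on edges with those of the target, each pair lying in one edge piece. Every such point of $H_m$ is a point of the source. This proves the second sentence. Any other stratum was either cancelled, in which case its base is planar, or has its horizontal boundary in the spheres of $G_m$.
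\end{proof}

For $j\ge1$, the fiber $H_{j+1}$ consists of part of $H_j$ and new material in special pieces. So no step of the sweep removes any part of the source side of a through stratum from the fiber.

\section{Triangulating the fibers}\label{sec:tri}

The number of cells of $F$ is not bounded in terms of $t$, and neither is the genus of $S$. We now construct a triangulation of $F$ in which only $O(t)$ triangles matter.

\subsection{The active part}

Two points of $F$ are \emph{equivalent} if they are joined by a chain of vertical arcs of through strata. At most one such arc leaves a point on each side of $F$. A chain runs monotonically through a stack of parallel cells, or parallel sides of cells. So each equivalence class is a finite chain. It lies in every handle that contains one of its points, and it meets each cell in $O(1)$ points.

The \emph{active part} of $F$ is the union of the closed cells that do not have through strata on both sides. It contains all special cells and all the surfaces $Z$.

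\begin{lemma}\label{lem:active}
Every equivalence class contains at least one and at most $O(1)$ active points.
\end{lemma}

\begin{proof}
The ends of the chain are active. Any other active point lies in a cell that has a through stratum on a certain side, and also in a cell that does not. The piece on that side of the second cell is then special. But the class lies in at most three handles, and they contain $O(1)$ special cells.
\end{proof}

\subsection{The main construction}

\begin{proposition}\label{prop:tri}
There is a triangulation $T_F$ of $F$ with the following properties.
\begin{enumerate}[(i)]
\item The special cells and the horizontal boundaries of the strata are subcomplexes. The vertical projection between the two sides of a through stratum is simplicial.
\item Only $O(t)$ triangles meet the active part.
\item Let $B\times I$ be a stratum with $B$ planar, with $n$ triangles in $B\times\bdy I$. Let $b,b_0$ be distinct components of $\bdy B$, and let $\widetilde B$ be the infinite cyclic cover in which all the other components lift to circles. Then there is an embedded path $\alpha\subset B$, and there are embedded edge paths $\gamma_i\subset B\times i$ for $i=0,1$, such that a lift of $\gamma_i$ to $\widetilde B$ meets $O(n)$ lifts of $\alpha$. All three paths run from $b$ to $b_0$ and meet $b\cup b_0$ only at their endpoints.
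\end{enumerate}
\end{proposition}

\begin{proof}
\setcounter{step}{0}
\begin{step}[Sectors]
Let $\Gamma_0$ be the union of the boundaries of the special cells, and let $\Gamma$ be the set of points equivalent to points of $\Gamma_0$. The frontier of the horizontal boundary of each stratum lies in $\Gamma_0$. It follows that $\Gamma$ is a union of sides of cells, which fall into $O(t)$ equivalence classes. By Lemma~\ref{lem:active}, only $O(t)$ of these sides are active. Also $\bdy F\subset\Gamma$, because all strata that meet $\bdy M$ are through strata.

Call the components of $F-\Gamma$ \emph{sectors}. A side of a through stratum is a union of closed sectors, and vertical projection carries these to sectors. So the sectors are arranged in finite chains of equivalent copies. A sector cannot occur twice in a chain, since its points would then have infinite chains.

Each chain contains an active sector. An active sector lies in a special cell, in a surface $Z$, or in the horizontal boundary of a stratum that is not a through stratum. By Lemma~\ref{lem:end}, all sectors are therefore planar. Moreover, the active sectors have $O(t)$ boundary components altogether.
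\end{step}

\begin{step}[Cutting along shortest arcs]
Give $F$ a smooth Riemannian metric in which the two horizontal cells of every regular piece are isometric by vertical projection. We require that every side of a cell be a geodesic of length $1$, that all corners have angle $2\pi/3$, and that the $\frac1{10}$-neighborhood of the sides be flat. Such a metric is obtained by choosing it on one cell in each parallel family.

If a sector has more than one boundary component, take a shortest path $\beta$ in its metric completion between two different components. This is an embedded geodesic with interior in the sector. Add $\beta$ and its equivalent copies to the graph, and make the points equivalent to its ends into vertices. Each sector in the chain loses one boundary component. Repeat this with the new sectors.

After $O(t)$ repetitions we have a graph $\Gamma'$, invariant under equivalence, whose complementary regions are open discs. It has $O(t)$ classes of edges, and so $O(t)$ active edges. Let $T_F$ be the second barycentric subdivision of this cell structure, chosen on one member of each chain of edges or faces and copied to the others. Then (i) holds.

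There are $O(t)$ active triangles, and hence $O(t)$ classes of triangles. A triangle that meets the active part has an active vertex. By Lemma~\ref{lem:active}, each class has $O(1)$ such members. This proves (ii).
\end{step}

\begin{step}[The winding estimate]
In the situation of (iii), both copies of $B$ carry the same metric. Let $\alpha$ be a shortest path in $B$ from $b$ to $b_0$. The graph $\Gamma'\cap(B\times i)$ is connected, since its complementary regions are discs. Choose $\gamma_i$ in this graph. It has $O(n)$ edges, so it suffices to show that a lift of one edge of $\Gamma'$ meets $O(1)$ lifts of $\alpha$.

First consider a side of a cell, and divide it into arcs of length $\frac1{20}$. If a lift of one of them met two lifts of $\alpha$, then, because $\alpha$ is shortest, there would be an essential loop in $B$ of length at most $\frac1{10}$ through a point of the side. This loop would lie in a flat disc that meets $B$ in simply connected sets, which is absurd.

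Now consider an arc $\beta\subset B\times i$ added in Step 2, and let $\sigma\subset B\times i$ be the sector it cut at that time. Since $B$ is planar, the ends of $\beta$ lie in different components of the complement of $\sigma$. Every path in $B$ between these ends thus contains a subpath that crosses $\sigma$ between two different boundary components. So $\beta$ is a shortest path in all of $B$.

Suppose that the interior of a lift of $\beta$ met two lifts of $\alpha$. Then two interior points of $\beta$ would be joined by different subpaths of $\alpha$ and $\beta$, both shortest. Exchanging them would give a shortest path that starts along $\beta$ and leaves it at an interior point of $B$. This is impossible, since geodesics do not branch. Hence a lift of $\beta$ meets at most three lifts of $\alpha$.\qedhere
\end{step}
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

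\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemmas~\ref{lem:layer} and~\ref{lem:prep}, it suffices to find a complete sequence of $O(t)$ moves.

\setcounter{step}{0}
\begin{step}[Triangulating the sweeps]
For a special piece $h$, let $|h|$ be one more than the number of triangles of $T_F$ on its boundary. By Proposition~\ref{prop:tri}(ii), we have $\sum_h|h|=O(t)$.

In each slab we triangulate the fibers of $G_j$ and $G_j'$ inductively, starting from $T_F$ on the source. In one step we keep the triangulation of everything that remains, except in the special pieces adjacent to the cancelled stratum or to the initial band. In these pieces we use $O(|h|)$ triangles, and we make the cells, the band $\rho$ and the replaced discs into subcomplexes. In an inserted annulus $b\times I$ we also make some vertical arc an edge path.

This is possible because $h$ is a face or tetrahedron piece. It is adjacent to $O(1)$ edge pieces, so it is affected by $O(1)$ steps, and the surfaces meet it in one of a bounded number of combinatorial ways. The only other constraint comes from the vertices of $T_F$ on its boundary, and there are $O(|h|)$ of those.

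Call a triangle \emph{created} if it is inserted into the fiber during a sweep. This includes the triangles of $Z$ inserted in a first step. In all the sweeps together, $O(t)$ triangles are created.
\end{step}

\begin{step}[The cost of one change]
A sweep now consists of changes of three kinds. We claim that each can be carried out by Pachner moves supported in the changed region, and that their number is at most a constant times the number of triangles deleted and created. Fibers are identified as in Section~\ref{sec:conv}.

The first kind retriangulates some cells, and Lemma~\ref{lem:moves}(i) applies. The second kind replaces a disc. Since $\pi_2(R)=0$, a homeomorphism between the two discs that fixes their frontier gives the correct identification. So Lemma~\ref{lem:moves}(i) applies again.

The third kind replaces an annulus $U$ by $b\times I$, as in Lemma~\ref{lem:step}(ii). Let $n$ be the number of triangles in $U$. Take $\alpha,\gamma_0,\gamma_1$ from Proposition~\ref{prop:tri}(iii), and extend each along $b_0$ to an endpoint of $e$. Joining them along a side of $\rho$, we get spanning arcs $\hat\alpha$ and $\gamma$ of $U$, where $\hat\alpha$ uses the two copies of $\alpha$ and the edge path $\gamma$ uses $\gamma_0$ and $\gamma_1$.

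By the last sentence of Lemma~\ref{lem:step}, the preimage of $B\times i$ in the universal cover of $U$ is $\widetilde B$. So a lift of $\gamma$ meets $O(n)$ lifts of $\hat\alpha$. The correct identification is \eqref{eq:annulus}, which makes $\hat\alpha$ vertical. Under it, a lift of $\gamma$ meets $O(n)$ lifts of any vertical arc. Lemma~\ref{lem:moves}(ii) now proves the claim.

Finally, by Lemma~\ref{lem:end} and Proposition~\ref{prop:tri}(i), the normal isotopy from $H_m$ to the target matches the two triangulations outside the special pieces of the slab. So one more change of the first kind takes us to $T_F$ on the target.
\end{step}

\begin{step}[Adding up]
A deleted triangle was either created, or belongs to the source fiber and not to a through stratum of the slab. In the second case it is active. No triangle is deleted twice in one sweep, and each fiber borders at most two slabs. So the sweeps cost $O(t)$ moves in total.

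Reverse the sweeps that go downward and concatenate them all, going once around $M$. In the infinite cyclic cover, this joins a triangulated fiber to its deck translate. After reversing the whole sequence if necessary, we have $O(t)$ moves from a triangulation $T$ of $S$ to $f(T)$.
\end{step}

\begin{step}[Completeness]
Whenever the sequence passes through a fiber of $F$, refresh all of its active vertices. In cases (A) and (B), also refresh the vertices of $Z$ that lie on $H_1$ when passing through $H_1$. By Proposition~\ref{prop:tri}(ii) and Step 1, this adds $O(t)$ moves.

Follow a point of a fiber of $F$ upward. If it is not active, then it lies on a through stratum of the next slab, and the identifications carry it to the next point of its equivalence class. The class is a finite chain whose ends are active. So the point eventually becomes active, and then the simplex containing it is removed. Hence the sequence is complete.\qedhere
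\end{step}
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:stable}]
The first statement follows from Lemma~\ref{lem:layer} and Theorem~\ref{thm:main}, applied to each $f^n$. The Gromov--Thurston inequality \cite{Thu79} gives $n\vol(M)=\vol(M_n)\le v_3\Delta(M_n)$, and this proves the second.

By a theorem of J{\o}rgensen and Thurston (see \cite{KR11}), for each Margulis constant a neighborhood of the thick part of $M$ can be triangulated with at most a constant times $\vol(M)$ tetrahedra. For a Margulis constant that is small compared to $\eps$, this neighborhood is homeomorphic to the compact manifold $M$. This proves the third statement.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:product}]
Attach to each end a layer of prisms over its triangles, each cut into three tetrahedra, and then divide every tetrahedron into four. Generic middle levels of the two layers are normal surfaces $F_-$ and $F_+$ with at most one cell in each handle.

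Carry out the construction in the region between them, with $F_\pm\in\calF$. All cells of $F_\pm$ are active, and we add their boundaries to $\Gamma_0$. This adds $O(t)$ sides and keeps the active sectors planar. Steps 1--3 above join the restrictions of $T_F$ to $F_-$ and $F_+$ by $O(t)$ moves. These restrictions have $O(t)$ triangles and subdivide the cells of $F_\pm$. The sides of the cells cross the vertical projections of $T_0$ and $T_1$ in $O(t)$ points. So Lemma~\ref{lem:moves}(i) joins the restrictions to $T_0$ and $T_1$ by $O(t)$ more moves.
\end{proof}

For Theorem~\ref{thm:fixed} we need three results from geometric group theory.

\begin{enumerate}
\item[(G1)] The group $\Mod(S)$ acts by isometries on an injective metric space so that the orbit maps are quasi-isometries \cite{HHP23}.
\item[(G2)] An injective metric space has barycenter maps $\operatorname{bar}(x_1,\dots,x_n)$ that are symmetric, commute with isometries, and are $\frac1n$-Lipschitz in each variable \cite{Lan13,DL16}.
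\item[(G3)] If $f\in\Mod(S)$ has infinite order, then $\lim|f^n|/n>0$ \cite{FLM01}.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
Put $\tau(f)=\min_g|g^{-1}fg|$ and $\bar\tau(f)=\lim|f^n|/n$. We write $\lesssim$ for inequalities up to factors that depend on $S$ and the generating set. We will show that
\[
\bar\tau(f)\lesssim\ell_\calP(f)\lesssim\Delta(M)\lesssim\tau(f)\lesssim\bar\tau(f).
\]
The second inequality is part of Corollary~\ref{cor:stable}. For the third, fix a triangulation $T$. Then $d_\calP(T,g(T))\lesssim|g|$ for all $g$. Apply this to a shortest conjugate of $f$, refresh the vertices of $T$, and use Lemma~\ref{lem:layer}.

For the first inequality, let $r=b_1(S)$. A \emph{spine} is a connected embedded graph of rank $r$, without vertices of degree one, whose fundamental group maps onto $\pi_1(S)$. We consider spines up to isotopy after pushing them off $\bdy S$, and ignore vertices of degree two. Call two spines \emph{adjacent} if they lie in a common connected graph of rank at most $r+4$. Spines have finite stabilizers in $\Mod(S)$, and there are finitely many orbits of spines and of adjacent pairs. So if $\Theta_1,\dots,\Theta_p$ represent the orbits and $g\Theta_i$ is adjacent to $g'\Theta_j$, then $|g^{-1}g'|\lesssim1$.

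Let $\Theta$ be a spine in the 1-skeleton of a triangulation, and perform a move whose support has closure $D$. If $\Theta$ misses $D$, keep it. Otherwise $\Theta\cup\bdy D$ is connected of rank at most $r+4$. Deleting its part inside $D$ leaves a connected subgraph of the new 1-skeleton that still carries $\pi_1(S)$. This subgraph contains a spine, which is adjacent to $\Theta$. Thus a path of length $k$ from $T$ to $f^n(T)$ gives a chain of $k$ adjacencies from a spine in $T$ to a spine in $f^n(T)$. Since $T$ contains finitely many spines, $\bar\tau(f)\lesssim\ell_\calP(f)$.

For the last inequality, take a point $x$ in the space given by (G1). By (G2), the barycenter of $x,f(x),\dots,f^{n-1}(x)$ is moved by $f$ a distance of at most $d(x,f^n(x))/n$. Taking $n$ large and approximating this barycenter by an orbit point gives $\tau(f)\lesssim\bar\tau(f)+1$. In particular, only finitely many conjugacy classes have $\bar\tau\le1$. By (G3), $\bar\tau$ is therefore bounded away from zero on elements of infinite order, and $\tau(f)\lesssim\bar\tau(f)$.
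\end{proof}

\section{An example}\label{sec:example}

Let $M$ be a closed fibered hyperbolic 3-manifold with $b_1(M)\ge2$, for instance the mapping torus of a pseudo-Anosov element of a Torelli group. By Theorem~\ref{thm:main}, all of its monodromies can be expressed by a bounded number of Pachner moves. We show that this fails for one-vertex triangulations. The obstruction is homological: the vertex traces out a knot that meets the fiber once.

\begin{proof}[Proof of Theorem~\ref{thm:example}]
Let $\phi\in H^1(M;\ZZ)$ be a primitive class in the open cone over the face. Suppose that at most $k$ flips take a one-vertex triangulation $T$ of the fiber to $f(T)$. After an isotopy, $f$ fixes the vertex. The vertex then traces out a knot $K\subset M$ with $\phi(K)=\pm1$.

Every edge of $T$ is an essential simple closed curve, and the mapping class of $f$ is pseudo-Anosov. So no edge is periodic, and each is eventually flipped when the sequence of flips is continued periodically. Layering gives an ideal triangulation of $M-K$ with at most $k$ tetrahedra.

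For fixed $k$ there are thus finitely many possibilities for $M-K$. The meridian of $K$ bounds the punctured fiber, so it is the unique slope that is rationally null-homologous in the complement. Hence $M-K$ determines the pair $(M,K)$ up to homeomorphism. By Mostow rigidity, the homeomorphisms of $M$ act on $H_1(M;\ZZ)$ through a finite group. So there are finitely many possibilities for the homology class of $K$.

It follows that $\phi$ lies on one of finitely many affine hyperplanes $\{\phi(K)=\pm1\}$. The primitive classes have positive density in the open cone, so for every $k$ some of them lie on none of these hyperplanes.
\end{proof}

\end{document}
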